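\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\BC}{{\mathbb C}}
\newcommand{\BF}{{\mathbb F}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\sm}{{\rm sm}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}

\begin{document}

\title{On local systems with infinitely many special divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

\subsection{}
In his work on Kashiwara's conjecture Drinfeld \cite{Dr1} lets
a Galois group act on a space of $l$-adic local systems and
looks for periodic points of Frobenius. Over $\bar\BF_p$ these
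points are the {\it arithmetic\/} local systems. They are the
ones to which the theory of weights applies, and the
irreducible ones are expected to have geometric origin. One
would like to recognize them by their geometry. We show that,
in any characteristic, a local system is forced to be
arithmetic if it has too many divisors of Noether--Lefschetz
type. For curves over $\bar\BF_p$ this gives a necessary and
sufficient condition for geometric origin.

\subsection{Definitions} \label{defs}
Let $k$ be an algebraically closed field, $l$ a prime
invertible in $k$, and $X$ a smooth connected variety over
$k$. ``Local system'' means ``lisse $\bar\BQ_l$-sheaf''. A
local system $V$ on $X$

(i) is {\it strongly irreducible\/} if every open subgroup of
$\pi_1(X)$ acts irreducibly on its stalk;

(ii) is {\it arithmetic\/} if $X$ has a model over a finitely
generated field $k_0\subset k$ such that the isomorphism class
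of $V$ has a finite $\Aut(k/k_0)$-orbit;

(iii) {\it comes from a curve\/} if for some smooth connected
$X'$ and some dominant generically finite morphism $X'\to X$
the local system $V|_{X'}$ is the pull-back of a local system
on a smooth curve.

A prime divisor $Z\subset X$ is {\it special\/} for $V$ if
both $V$ and $V^\vee$ have a nonzero section on the smooth
locus $Z^{\sm}$ (equivalently, on the normalization of $Z$).

\subsection{Main Theorem} \label{main}
{\it Let $V$ be a strongly irreducible local system on $X$
with infinitely many special divisors. Then $V$ is arithmetic
or comes from a curve.}

\medskip

{\bf Remarks.} (i) $X$ need not be proper, and nothing is
assumed about the ramification of $V$ at infinity.

(ii) Both alternatives occur. For a local system pulled back
from a curve all fibers are special. Humbert surfaces are
special for the rank $5$ local system on a moduli space of
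principally polarized abelian surfaces with level structure.
Finitely many special divisors are not enough: for every
nonzero $L$ on a curve $C$ the diagonal of $C\times C$ is
special for $L^\vee\boxtimes L$.

(iii) Let $k=\bar\BF_p$, and suppose that $V$ is as in the
theorem and does not come from a curve. Then $V$ has a model
over a finite field with determinant of finite order. This
model is pure \cite{La}, has Frobenius traces in a number
field \cite{De2}, and has $l'$-adic companions \cite{Dr2}.
Kashiwara's conjecture holds for the intermediate extensions
of $V$ (see \S1.8 of \cite{Dr1} and \cite{Zu}).

\subsection{Corollary} \label{drop}
{\it Let $L$ be a local system on $X$ whose algebraic
monodromy group $G$ is connected and reductive. Let $\fa$ be a
simple ideal of $\Lie G$, regarded as a local system on $X$.
Suppose that $\fa$ is not arithmetic and does not come from a
curve. Then for all but finitely many prime divisors
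$Z\subset X$ the following holds: if a reductive subgroup
$H\subset G$ contains the monodromy group of $L|_{Z^{\sm}}$
then $\Lie H\supset\fa$.}

\medskip

The part of Kashiwara's conjecture concerning nearby cycles
implies that the monodromy group of $L|_{Z^{\sm}}$ is itself
reductive. In characteristic $0$ this is a theorem
(\cite{Dr1} together with \cite{BK} or \cite{Ga}; see also
\cite{MoT}). There the corollary says that $\fa$ survives on
almost every divisor.

\subsection{Corollary} \label{comm}
{\it Let $L$ be a strongly irreducible local system of rank
$\ge 2$ on a smooth connected curve $C$. Consider the
following properties:

(a) there are infinitely many irreducible closed curves
$Z\subset C\times C$ such that the two pull-backs of $L$ to
$Z^{\sm}$ are isomorphic;

(b) $L$ is arithmetic;

(c) $L$ has geometric origin.

\noindent Then (a) implies (b). If $k=\bar\BF_p$ then the
three properties are equivalent.}

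\subsection{}
The models for these statements come from the theory of
lattices. Corollary \ref{comm} is modeled on Margulis's
commensurator criterion \cite{Ma}. Theorem \ref{main} is
modeled on the theorem that a hyperbolic manifold of finite
volume with infinitely many totally geodesic hypersurfaces is
arithmetic. This is due to Margulis--Mohammadi \cite{MM} and
Bader--Fisher--Miller--Stover \cite{BFMS1} in the real case
(dimension $\ge 3$), and to the latter authors \cite{BFMS2}
and Baldi--Ullmo \cite{BU} in the complex case. For integral
variations of Hodge structure see \cite{BKU}. In those works
``arithmetic'' refers to a lattice rather than to a Galois
orbit, and the tools are homogeneous dynamics and Hodge
theory. S.~Mochizuki \cite{MoS} applied Margulis's criterion
to correspondences on complex curves, and Krishnamoorthy
\cite{Kr} began the study of its analog in characteristic $p$.

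\subsection{}
Here is the idea of the proof. At a point where two special
divisors meet one can pair a section of $V$ on the first with
a section of $V^\vee$ on the second. Galois conjugation
preserves these numbers. If $V$ is not arithmetic then its
conjugates fill an $l$-adic analytic arc, along which all the
numbers stay constant up to a common factor. This confines the
loops in $X$ determined by the intersection points to a subset
of $\pi_1(X)$ of measure $0$. So on a suitable finite covering
of $X$ most pairs of lifts of special divisors are disjoint,
and the Hodge index theorem allows this only for fibers of a
map to a curve.

The Galois action on spaces of local systems is used as in
\cite{Dr1} and its sequels \cite{Li}, \cite{EK}. The analytic
arc is the one from the Skolem--Mahler--Lech method, in the
form given by Bell \cite{Be} and Poonen \cite{Po}. The idea of
applying the Hodge index theorem to the lifts of a curve to a
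covering goes back at least to Nori \cite{No}. The proof of
Theorem \ref{main} uses neither weights nor the Langlands
correspondence.

\subsection{}
I do not prove that the local systems of Theorem \ref{main}
have geometric origin, except in the situation of Corollary
\ref{comm} over $\bar\BF_p$. Special subvarieties of higher
codimension are not treated either.

\section{Outline of the proof} \label{outline}

Here we deduce Theorem \ref{main} from five lemmas, which are
proved in \S\S\ref{compact}--\ref{cover}.

\subsection{} \label{notat}
We use only \'etale coverings whose monodromy group is a
finite $l$-group. A {\it path\/} is an isomorphism between
fiber functors on the category of such coverings. Fix
$x\in X(k)$ and let $\pi$ be the group of loops at $x$, i.e.,
the maximal pro-$l$ quotient of $\pi_1(X,x)$. It is
topologically finitely generated because $H^1(X,\BF_l)$ is
finite.

Suppose that $X=\bar X\setminus D$, where $\bar X$ is smooth
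and $D$ is a strict normal crossings divisor. For
$\xi\in\bar X(k)$ let $X_\xi$ be the preimage of $X$ in the
henselization of $\bar X$ at $\xi$. By Abhyankar's lemma the
group of loops in $X_\xi$ is $I_\xi=\BZ_l(1)^r$, where $r$ is
the number of components of $D$ through $\xi$. Fix a generator
of $\BZ_l(1)$, and call an element of $I_\xi$ {\it positive\/}
if all its coordinates are positive integers.

\subsection{Lemma} \label{reduction}
{\it It suffices to prove Theorem \ref{main} under the
following assumptions.

(a) $X=\bar X\setminus D$ as in \ref{notat}, with $\bar X$
projective of dimension $d\ge 2$.

(b) $k$ is the algebraic closure of a finitely generated field
$k_0$, over which $\bar X$, $x$, and the components of $D$ are
defined.

(c) $V$ is given by a continuous homomorphism
$\rho:\pi\to 1+l^2M_n(O)$, where $O$ is the ring of integers
of a finite extension $E\supset\BQ_l$.

(d) For every $\xi\in\bar X(k)$, a character of $I_\xi$ which
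occurs in $V$ and is trivial on some positive element is
trivial.}

\medskip

{\it For the rest of this section we assume (a)--(d) and
suppose that $V$ is not arithmetic.} We must show that $V$
comes from a curve. The group $\Gamma:=\Aut(k/k_0)$ acts on
the scheme $X$ and acts continuously on $\pi$. Write
$O\langle m\rangle$ for the ring of power series in $m$ whose
coefficients lie in $O$ and tend to $0$. By Strassmann's
theorem a nonzero element of $O\langle m\rangle$ has finitely
many zeros in $\BZ_l$.

\subsection{Lemma} \label{arc}
{\it There is a $\sigma\in\Gamma$ with the following
properties, where $\rho_m:=\rho\circ\sigma^m$ for $m\ge 0$.

(a) $\sigma$ acts on $\BZ_l(1)$ by a scalar of infinite order.

(b) For each $\gamma\in\pi$ the entries of $\rho_m(\gamma)$,
as functions of $m$, are given by elements of
$O\langle m\rangle$.

(c) The representations $\rho_m$ are irreducible and pairwise
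non-isomorphic over $\bar\BQ_l$.}

\medskip

Fix such a $\sigma$. Let $\cF$ be the $\bar\BQ_l$-space of
functions on $\pi$ spanned by the matrix coefficients of
$\rho_0,\ldots,\rho_n$. It has finite dimension.

\subsection{Lemma} \label{thin}
{\it There is a finite quotient $Q$ of $\pi$ such that for
every nonzero $F\in\cF$ the image in $Q$ of the zero set of
$F$ has at most $|Q|/4$ elements.}

\subsection{} \label{holonomy}
For a prime divisor $Z\subset X$ let $\tilde Z$ be the
normalization of its closure in $\bar X$, and let
$Z^\circ\subset\tilde Z$ be the preimage of $X$. Choose once
and for all a point $z\in Z^\circ(k)$ and a path in $X$ from
$x$ to $z$. The loops in $Z^\circ$ then define a subgroup
$\Delta_Z\subset\pi$.

Let $Z,Z'$ be prime divisors, possibly equal. A {\it
meeting\/} of $Z$ and $Z'$ is a pair
$\mu=(u,u')\in\tilde Z(k)\times\tilde Z'(k)$ such that $u$ and
$u'$ have the same image $\xi\in\bar X$. We allow $\xi\in D$.
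Let $\zeta$, $\zeta'$ be geometric generic points of the
henselizations of $\tilde Z$ at $u$ and of $\tilde Z'$ at
$u'$. Both map to $X_\xi$. The paths from $\zeta'$ to $\zeta$
in $X_\xi$ form an $I_\xi$-torsor $T_\mu$.

Given $t\in T_\mu$, go from $x$ to $z'$ by the chosen path,
then to $\zeta'$ inside $Z'^\circ$, then to $\zeta$ by $t$,
then to $z$ inside $Z^\circ$, and back to $x$ by the chosen
path. The resulting loops form a double coset
$\Delta_Z\,\eta_t\,\Delta_{Z'}\subset\pi$. Let $\Hol(Z,Z')$ be
the union of these double cosets over all meetings $\mu$ and
all $t\in T_\mu$.

\subsection{Lemma} \label{rigid}
{\it If $Z$ and $Z'$ are special then some nonzero $F\in\cF$
vanishes on $\Hol(Z,Z')$.}

\subsection{} \label{lifts}
Let $Y\to X$ be the Galois covering corresponding to the group
$Q$ from \ref{thin}. Put $q:=|Q|$, and let $\bar Y$ be the
normalization of $\bar X$ in $Y$. Transporting a point $y$ of
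the fiber $Y_x$ to $z$ singles out a connected component of
$Y\times_XZ^\circ$. Let $Z_y\subset\bar Y$ be the closure of
its image. We claim that special divisors $Z,Z'$ (possibly
equal) have the following property:
\begin{equation} \label{sparse}
\#\{\,y\in Y_x\mid Z_y\cap Z'_{y'}\ne\emptyset\,\}\le q/4
\qquad\mbox{for every } y'\in Y_x .
\end{equation}

Indeed, let $\bar y\in Z_y\cap Z'_{y'}$ be a closed point and
$\xi$ its image in $\bar X$. Lift $\bar y$ to the
normalizations of $Z_y$ and $Z'_{y'}$. The images of the lifts
in $\tilde Z$ and $\tilde Z'$ form a meeting $\mu$. Since
$\bar Y$ is normal, $\bar y$ determines a connected component
$Y_{\bar y}$ of $Y\times_XX_\xi$. The points $\zeta$ and
$\zeta'$ lift to geometric generic points of $Z_y$ and
$Z'_{y'}$ lying in $Y_{\bar y}$. Some $t\in T_\mu$ carries the
second lift to the first. Hence $y=\eta y'$ for some
$\eta\in\Delta_Z\eta_t\Delta_{Z'}\subset\Hol(Z,Z')$. Now
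(\ref{sparse}) follows from \ref{rigid} and \ref{thin}.

\subsection{Lemma} \label{hodge}
{\it Let $\cZ$ be an infinite set of prime divisors of $X$
such that (\ref{sparse}) holds for all $Z,Z'\in\cZ$. Then
infinitely many members of $\cZ$ have pairwise disjoint
closures in $\bar X$.}

\subsection{End of the proof}
We use the following theorem of Bogomolov, Pirutka, and
Silberstein (\cite{BPS}, Theorem 1.1), which extends a result
of Totaro \cite{To}. If a normal proper variety over an
algebraically closed field carries infinitely many pairwise
disjoint prime divisors, then it has a surjective morphism to
a smooth projective curve which maps each of them to a point.

By \ref{lifts} and \ref{hodge} we get a morphism
$f:\bar X\to B$ onto a curve which contracts infinitely many
special divisors. After Stein factorization the general fiber
of $f$ is integral (\cite{Ba}, Corollary 7.3). Let
$g:U\to B$ be the restriction of $f$ to the open set
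$U\subset X$ where $f$ is smooth. Replace $B$ by a dense open
subset and $U$ by its preimage. Then we can assume that the
fibers of $g$ are irreducible, and that $W:=g_*V$ is lisse
with stalks $H^0(g^{-1}(b),V)$ (\cite{De1}, Theorem 1.9). Some
fiber of $g$ is a dense open subset of a special divisor, so
$W\ne 0$. The morphism $g^*W\to V|_U$ is injective and $V|_U$
is irreducible. So it is an isomorphism, and $V$ comes from a
curve. \hfill\qedsymbol

\section{Choice of a compactification} \label{compact}

In this section we prove Lemma \ref{reduction}. If
$\dim X\le 1$ the theorem is trivial, so let $\dim X\ge 2$.

\subsection{} \label{alter}
Let $X'\to X$ be proper, surjective, and generically finite,
with $X'$ smooth and connected. It suffices to prove the
theorem for $V':=V|_{X'}$. Indeed, the image of $\pi_1(X')$ in
$\pi_1(X)$ is open, so $V'$ is strongly irreducible. Every
special divisor of $X$ is dominated by a prime divisor of
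$X'$, which is special for $V'$. If $V'$ comes from a curve
then so does $V$. Finally, only finitely many irreducible
local systems on $X$ have a given pull-back to $X'$, because
all of them occur in one induced representation. So if $V'$ is
arithmetic then so is $V$.

Passing to a finite \'etale covering we achieve
\ref{reduction}(c). By de Jong's theorem (\cite{dJ}, Theorem
4.1) we can then achieve \ref{reduction}(a).

\subsection{}
To achieve \ref{reduction}(d) we modify $\bar X$ along $D$.
Consider the conical complex of $(\bar X,D)$. It has a cone
$\BR_{\ge 0}^r$ with lattice $\BZ^r\subset I_\xi$ for each
connected stratum, $\xi$ being a point of the stratum. The
finite set of characters $\lambda$ of $I_\xi$ occurring in $V$
depends only on the stratum. By \ref{reduction}(c) the values
of $\lambda$ are congruent to $1$ modulo $l^2$, so they form a
torsion-free group. Therefore the kernel of
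$\lambda|_{\BZ^r}$ equals $\BZ^r\cap N_\lambda$ for a rational
subspace $N_\lambda\subset\BR^r$.

Choose a regular projective subdivision of the complex in
which each $N_\lambda\cap\BR^r_{\ge 0}$ is a union of cones,
and replace $\bar X$ by the corresponding toroidal
modification (\cite{KKMS}, Ch.~II). This does not change $X$.
At a point of the new $\bar X$ the group of local loops is
topologically generated by the lattice of a new cone $\tau$.
Its characters occurring in $V$ are restrictions of the old
characters $\lambda$. If $\lambda$ kills a positive element,
then $N_\lambda$ meets the relative interior of $\tau$. So
$N_\lambda\supset\tau$, and the restriction of $\lambda$ is
trivial.

\subsection{}
Let $k_0\subset k$ be a finitely generated field over which
$\bar X$, $x$, and the components of $D$ are defined. Let
$k_1$ be its algebraic closure in $k$, and $X_1$ the model of
$X$ over $k_1$. The pro-$l$ fundamental groups of $X$ and
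$X_1$ are the same (\cite{Or}, Corollary 4.5), so $V$ is the
pull-back of a local system $V_1$ on $X_1$. The conclusion of
the theorem for $V_1$ implies it for $V$. It remains to check
that $V_1$ has infinitely many special divisors.

This is clear if all special divisors of $V$ are defined over
$k_1$. Suppose that a special divisor $Z$ is not. Spread
$Z^{\sm}$ out to a locally closed subscheme of $X_1\times B$
which is smooth with geometrically irreducible fibers over an
integral $k_1$-variety $B$. By generic base change \cite{De1},
after shrinking $B$ the closure of every closed fiber is
special for $V_1$. These closures are infinite in number,
since otherwise $Z$ would be the base change of one of them.
\hfill\qedsymbol

\section{Galois conjugates} \label{galois}

\subsection{} \label{poonen}
We need the following result (\cite{Po}, Theorem 1). Let
$O\langle y\rangle$ be the ring of restricted power series in
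$y=(y_1,\ldots,y_N)$, and let $\phi\in O\langle y\rangle^N$
satisfy $\phi(y)\equiv y\bmod l^2$. Then there is a
$\psi\in O\langle y,m\rangle^N$ such that $\psi(y,m)$ is the
$m$-th iterate of $\phi$ for every integer $m\ge 0$.

\subsection{Proof of Lemma \ref{arc}}
Write $\pi$ as a quotient of the free pro-$l$ group $\Phi$ on
generators $\gamma_1,\ldots,\gamma_s$. Let
$y=(Y_1,\ldots,Y_s)$ be a tuple of $n\times n$ matrices of
variables. The assignment $\gamma_i\mapsto 1+l^2Y_i$ extends
to a continuous homomorphism
$$\Phi\to 1+l^2M_n(O\langle y\rangle),\qquad
\omega\mapsto\omega(y),$$
because modulo each power of $l$ these matrices generate a
finite $l$-group. Let $\Phi'\subset\Phi$ be the open subgroup
defined by $\omega(y)\equiv 1\bmod l^4$. There is an open
subgroup $\Gamma_0\subset\Gamma$ such that for
$\sigma\in\Gamma_0$ each $\sigma(\gamma_i)\in\pi$ is the image
of $\gamma_i\omega_i$ for some $\omega_i\in\Phi'$. For such a
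$\sigma$ put
$$\phi(y):=\bigl(l^{-2}((\gamma_i\omega_i)(y)-1)
\bigr)_{1\le i\le s}\,.$$
Then $\phi(y)\equiv y\bmod l^2$. A continuous homomorphism
$\rho':\pi\to 1+l^2M_n(O)$ has coordinates
$Y_i=l^{-2}(\rho'(\gamma_i)-1)$, and $\phi$ takes the
coordinates of $\rho'$ to those of $\rho'\circ\sigma$. Let
$y_0$ be the coordinates of $\rho$, and let $\omega\in\Phi$
lift $\gamma\in\pi$. Then
$\rho_m(\gamma)=\omega(\psi(y_0,m))$ with $\psi$ as in
\ref{poonen}. So (b) holds for every $\sigma\in\Gamma_0$.

The stabilizer in $\Gamma_0$ of the isomorphism class of
$\rho$ is a proper subgroup, because $V$ is not arithmetic.
The elements of $\Gamma_0$ acting on $\BZ_l(1)$ with finite
order also form a proper subgroup, because $k_0$ is finitely
generated. A group is not a union of two proper subgroups, so
we can choose $\sigma$ outside both. Then (a) holds.

Each $\rho_m$ is irreducible since $\sigma$ is an automorphism
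of $\pi$. Suppose that $\rho_a\simeq\rho_{a+b}$ with $b>0$.
Then $\rho_{jb}\simeq\rho$ for all $j\ge 0$. For each $\gamma$
the function $m\mapsto\Tr\rho_m(\gamma)-\Tr\rho(\gamma)$ has
infinitely many zeros, so it vanishes identically by (b). Thus
$\rho_1\simeq\rho$, contrary to the choice of $\sigma$. This
proves (c). \hfill\qedsymbol

\subsection{Remark} \label{connected}
The Zariski closure of any subgroup of $1+l^2M_N(O)$ is
connected. Indeed, for $g$ in this subgroup the entries of
$g^m$ belong to $O\langle m\rangle$. So $g$ lies in the
Zariski closure of $\{g^{jb}\mid j\ge 0\}$ for every $b>0$.

\subsection{Proof of Lemma \ref{thin}}
Let $\cF_E\subset\cF$ be the $E$-span of the matrix entries of
$\rho_0,\ldots,\rho_n$. Expand a nonzero $F\in\cF$ in a basis
of $\bar\BQ_l$ over $E$. We see that its zero set $N(F)$ is
contained in that of a nonzero element of $\cF_E$. So it
suffices to consider $F\in\cF_E$.

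Let $K$ be the image of $\rho_0\oplus\ldots\oplus\rho_n$. It
is a compact $l$-adic Lie group, and $F$ is a linear function
on it. By \ref{connected} every non-empty open subset of $K$
is Zariski dense in $K$. So $F$ is a locally analytic function
which vanishes on no such subset, and $N(F)$ has Haar measure
$0$. As $N(F)$ is closed, there is an open normal subgroup
$\pi_F\subset\pi$ such that $N(F)\pi_F$ has measure $\le 1/4$
(the measure of $\pi$ being $1$).

On the compact complement of $N(F)\pi_F$ the function $|F|$
has a positive lower bound. So $N(F')\subset N(F)\pi_F$ for
all $F'$ near $F$. The projective space of $\cF_E$ is compact,
so it is covered by finitely many of these neighborhoods. Take
for $Q$ the quotient of $\pi$ by the intersection of the
corresponding subgroups $\pi_F$. \hfill\qedsymbol

\section{Proof of Lemma \ref{rigid}} \label{holsection}

\subsection{}
Since $\dim\cF<\infty$, it suffices to find a nonzero
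$F\in\cF$ vanishing on the double cosets which come from a
given finite set $M$ of meetings. Let $T$ be the disjoint
union of the torsors $T_\mu$, $\mu\in M$.

The local system $V_m:=(\sigma^m)^*V$ corresponds to $\rho_m$.
A section $v$ of $V_m$ on $Z'^\circ$ is a vector fixed by
$\rho_m(\Delta_{Z'})$. A section $w$ of $V_m^\vee$ on
$Z^\circ$ is a covector fixed by $\rho_m(\Delta_Z)$. Such a
pair defines a function on $T$:
\begin{equation} \label{angle}
a_{v,w}(t):=\langle w(\zeta),\,t\cdot v(\zeta')\rangle
=\langle w,\rho_m(\eta)v\rangle ,\qquad
\eta\in\Delta_Z\eta_t\Delta_{Z'}\,.
\end{equation}
As $Z$ and $Z'$ are special, we can fix a pair $v_0,w_0$ of
nonzero sections for $m=0$. Put $a:=a_{v_0,w_0}$.

\subsection{Lemma} \label{poly}
{\it On each $T_\mu$ the function $a$ is a polynomial of
degree $<n$.}

\begin{proof}
Let $\mu=(u,u')$ lie over $\xi$. The group $I_\xi$ is
commutative, so it acts on the local system $V|_{X_\xi}$.
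Choose a map from a germ of a smooth curve to $\tilde Z'$
which sends the closed point to $u'$ and the generic point
into $Z'^\circ$. The loop around the closed point gives an
element of $I_\xi$. Its coordinates are the orders of
vanishing on the curve of the components of $D$ through $\xi$,
so it is positive. It fixes $v_0$, and therefore it fixes the
component of $v_0$ in each generalized eigenspace of $I_\xi$.
By \ref{reduction}(d), $v_0$ lies in the generalized
eigenspace of the trivial character. On that space
$(t_1,\ldots,t_r)\in I_\xi$ acts as $\exp(\sum t_iN_i)$, where
the $N_i$ are commuting nilpotent operators. Any product of
$n$ of them is zero.
\end{proof}

\subsection{Lemma} \label{many}
{\it There are an integer $b>0$ and a vector space $A$ of
functions on $T$, $\dim A\le n$, such that the following holds
for every $m\ge 0$ divisible by $b$:

$(*)_m$ there are nonzero $v\in H^0(Z'^\circ,V_m)$ and
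$w\in H^0(Z^\circ,V_m^\vee)$ with $a_{v,w}\in A$.}

\begin{proof}
The varieties $\tilde Z$, $\tilde Z'$, their maps to $\bar X$,
and the meetings from $M$ are defined over a finite extension
of $k_0$. Choose $b$ so that $\theta:=\sigma^b$ fixes this
extension. For each $\mu\in M$ the automorphism $\theta$ acts
on the three henselizations involved. Lift its action to
$\zeta$ and $\zeta'$. Then $\theta$ acts on $T_\mu$ compatibly
with its action on $I_\xi$. The latter is multiplication by a
scalar $\kappa$ independent of $\mu$, and $\kappa\ne 1$ by
\ref{arc}(a). So $\theta$ has a fixed point $o_\mu$ in the
affine space $T_\mu\otimes\BQ_l$, and it acts on this space as
the homothety with center $o_\mu$ and ratio $\kappa$.

By \ref{poly} we can write $a=a_0+\ldots+a_{n-1}$, where $a_i$
is homogeneous of degree $i$ with respect to $o_\mu$ on each
$T_\mu$. Let $A$ be the span of the $a_i$. For $m=jb$ take
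$v:=(\theta^j)^*v_0$ and $w:=(\theta^j)^*w_0$. By transport of
structure,
$$a_{v,w}=a\circ\theta^j=\sum_i\kappa^{ij}a_i\in A .$$
\end{proof}

\subsection{Lemma} \label{all}
{\it Property $(*)_m$ holds for every $m\ge 0$.}

\begin{proof}
Since $\dim A<\infty$, membership in $A$ is defined by linear
equations each of which involves the values of a function at
finitely many points of $T$. By (\ref{angle}), $(*)_m$ says
that a certain system of bihomogeneous equations in $(v,w)$
has a solution in
$\mathbb P^{n-1}(\bar\BQ_l)\times\mathbb P^{n-1}(\bar\BQ_l)$.
The coefficients of each equation are polynomials, independent
of $m$, in the entries of finitely many matrices
$\rho_m(\gamma)$. By the Noetherian property it suffices to
solve each finite subsystem.

By elimination theory, a finite subsystem is solvable if and
only if certain polynomials in its coefficients vanish. By
\ref{arc}(b) these polynomials are restricted power series in
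$m$ over a finite extension of $E$. By \ref{many} they vanish
at infinitely many integers $m$. So they vanish identically.
\end{proof}

\subsection{}
For $m=0,\ldots,n$ choose $v^{(m)},w^{(m)}$ as in $(*)_m$. The
corresponding $n+1$ functions on $T$ lie in $A$. So they
satisfy a nontrivial linear relation, say with coefficients
$c_0,\ldots,c_n$. Put
$$F(\gamma):=\sum_{m=0}^n c_m\,
\langle w^{(m)},\rho_m(\gamma)v^{(m)}\rangle .$$
By (\ref{angle}), $F$ vanishes on
$\Delta_Z\eta_t\Delta_{Z'}$ for all $t\in T$. By \ref{arc}(c)
the $n+1$ matrix coefficients in this sum are nonzero and
linearly independent. So $F\ne 0$. \hfill\qedsymbol

\section{A lemma on coverings} \label{cover}

In this section we prove Lemma \ref{hodge}.

\subsection{} \label{surface}
Embed $\bar X$ in a projective space. Let $S$ be its geometric
generic linear section of dimension $2$ (if $d=2$ then
$S=\bar X$). This is a smooth projective surface over an
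algebraically closed extension of $k$. By Bertini's theorem
its preimage in $\bar Y$ is irreducible. Let $S'$ be the
normalization of this preimage. The morphism $\nu:S'\to S$ is
finite and Galois of degree $q$. The closure of a prime
divisor $Z\subset X$ cuts out a reduced curve on $S$, which we
also denote by $Z$. Let $\deg Z$ be its degree. Distinct
divisors give curves without common components. For $Z\ne Z'$
one has $Z\cdot Z'=0$ only if the closures of $Z$ and $Z'$ in
$\bar X$ are disjoint.

On the normal surface $S'$ we use Mumford's intersection form.
It is defined by pulling back to a resolution
$\hat S\to S'$, so it satisfies the Hodge index theorem. Let
$h$ be the pull-back of the hyperplane class. For an
irreducible curve $R\subset S'$ let $\hat R\subset\hat S$ be
its strict transform. The class $h$ is big on $\hat S$. So for
any divisor $P$ on $\hat S$ some $Nh-P$ is effective, and
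therefore $P\cdot\hat R/(h\cdot R)$ is bounded above
independently of $R$. Take for $P$ first a canonical divisor
$K_{\hat S}$ and then an ample one. Since
$R^2\ge\hat R^2\ge-2-K_{\hat S}\cdot\hat R$, we get:

(i) the ratio $R^2/(h\cdot R)$ is bounded below on the set of
all reduced curves $R\subset S'$;

(ii) the reduced curves $R\subset S'$ with bounded $h\cdot R$
lie in finitely many numerical classes.

\subsection{}
For $y\in Y_x$ let $R_y\subset S'$ be the closure of the curve
cut out by $Z_y$ on $\nu^{-1}(S\cap X)$. The Galois group
permutes the reduced curves $R_y$ transitively, and
$\sum_yR_y=e\,\nu^*Z$ for an integer $e$, $1\le e\le q$. Put
$$\alpha_y:=(q/e)R_y,\qquad \beta_y:=\alpha_y-\nu^*Z .$$
The average of the $\alpha_y$ is $\nu^*Z$, so $\beta_y$ is
orthogonal to all classes pulled back from $S$. By the Hodge
index theorem the intersection form is negative semidefinite
on the orthogonal complement of these classes. The number
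$\|Z\|:=(-\beta_y^2)^{1/2}$ does not depend on $y$.

Using primes for the objects attached to $Z'$, we have
$$\alpha_y\cdot\alpha'_{y'}
=q\,Z\cdot Z'+\beta_y\cdot\beta'_{y'}\,.$$
The Cauchy--Schwarz inequality gives
\begin{equation} \label{CS}
|\alpha_y\cdot\alpha'_{y'}-q\,Z\cdot Z'|\le\|Z\|\,\|Z'\| .
\end{equation}
Put $\epsilon(Z):=\max(0,-\alpha_y^2)$. By \ref{surface}(i)
there is a constant $c$ such that
\begin{equation} \label{adj}
\epsilon(Z)\le c\deg Z\qquad\mbox{for all }Z .
\end{equation}

\subsection{Lemma} \label{ineq}
{\it For all $Z,Z'\in\cZ$ one has
$q\,Z\cdot Z'\le\frac32\sqrt{\epsilon(Z)\epsilon(Z')}$.}

\begin{proof}
First we show that $\|Z\|^2\le\frac32\epsilon(Z)$. We have
$$\|Z\|^2=qZ^2-\alpha_y^2\le qZ^2+\epsilon(Z),$$
so we can assume that $Z^2\ge 0$. Fix $y'$. By (\ref{CS}) each
of the $q$ numbers $\alpha_y\cdot\alpha_{y'}$ is at most
$2qZ^2+\epsilon(Z)$. By (\ref{sparse}) at most a quarter of
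them are nonzero. Their average is $qZ^2$. Hence
$4qZ^2\le 2qZ^2+\epsilon(Z)$, i.e.,
$qZ^2\le\frac12\epsilon(Z)$, and the claim follows.

By (\ref{sparse}) there are $y,y'$ with
$\alpha_y\cdot\alpha'_{y'}=0$. For these, (\ref{CS}) gives
$q\,Z\cdot Z'\le\|Z\|\,\|Z'\|$.
\end{proof}

\subsection{The case of bounded degrees}
Suppose that $\deg Z$ is bounded on $\cZ$. Fix $y$. By
\ref{surface}(ii), after replacing $\cZ$ by an infinite subset
we can assume that the numerical class of $\alpha_y$ does not
depend on $Z$. Taking $Z'\ne Z$ we get
$\alpha_y^2=\alpha_y\cdot\alpha'_y\ge 0$. So $\epsilon(Z)=0$
for all $Z\in\cZ$. By \ref{ineq}, $Z\cdot Z'=0$ whenever
$Z\ne Z'$.

\subsection{The case of unbounded degrees}
Choose $Z_i\in\cZ$ with $\deg Z_i\to\infty$. The effective
classes of degree $1$ form a bounded subset of the real
N\'eron--Severi space of $S$. So we can assume that
$Z_i/\deg Z_i$ converges to a class $\Theta$, which has degree
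$1$. Fix $Z\in\cZ$. For large $i$, \ref{ineq} and (\ref{adj})
give
$$0\le q\,Z\cdot Z_i\le{\textstyle\frac32}\,c\,
\sqrt{\deg Z\cdot\deg Z_i}\,.$$
So $Z\cdot\Theta=0$ for all $Z\in\cZ$, and therefore
$\Theta^2=0$.

By the Hodge index theorem, minus the intersection form makes
$\Theta^\perp/\BR\Theta$ a Euclidean space. The images in this
space of distinct members of $\cZ$ have scalar products
$\le 0$. So only finitely many of these images are nonzero.
Any two of the remaining divisors satisfy $Z\cdot Z'=0$.

In both cases the lemma follows from the last sentence of the
first paragraph of \ref{surface}. \hfill\qedsymbol

\section{Proof of Corollaries \ref{drop} and \ref{comm}}

\subsection{Proof of Corollary \ref{drop}}
Passing to a connected finite \'etale covering changes neither
$G$ nor the hypotheses on $\fa$ (see \ref{alter}). So by
\ref{connected} we can assume that the monodromy group of
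every $L|_{Z^{\sm}}$ is connected. Then it suffices to
consider connected subgroups $H$. Put $\fg:=\Lie G$ and
$\fh:=\Lie H$, and suppose that $\fa\not\subset\fh$.

We claim that the exterior algebra $\bigwedge\fg$ contains an
$H$-invariant vector not killed by $\fa$. If
$[\fa,\fh]\not\subset\fh$, take a generator of
$\bigwedge^{\dim\fh}\fh$. Otherwise $\fa\cap\fh$ is a proper
ideal of $\fa$, so $[\fa,\fh]\subset\fa\cap\fh=0$. Then any
nonzero element of $\fa$ will do.

So $H$ fixes a nonzero vector in some irreducible summand $V$
of $\bigwedge\fg$ on which $\fa$ acts nontrivially. As $H$ is
reductive, it also fixes a nonzero vector in $V^\vee$. Thus
$Z$ is special for $V$, and $V$ is strongly irreducible
because $G$ is connected.

The local system $\fa$ is a direct summand of $\End V$. Each
of the properties \ref{defs}(ii), (iii) passes from $V$ to
direct summands of $\End V$. (For (iii), replace the curve by
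a finite \'etale covering so that the map on fundamental
groups becomes surjective.) So $V$ has neither property, and
by Theorem \ref{main} it has finitely many special divisors.
It remains to note that there are finitely many possibilities
for $V$. \hfill\qedsymbol

\subsection{Proof of Corollary \ref{comm}}
Assume (a). The local system $V:=L^\vee\boxtimes L$ on
$C\times C$ is strongly irreducible, and the curves from (a)
are special for it.

Suppose that $V$ comes from a curve. Then $V$ is trivial on
some smooth connected curve $C'$ with a non-constant map to
$C\times C$. So $\pi_1(C')$ acts by scalars on both pull-backs
of $L$. One of the projections $C'\to C$ is dominant, so an
open subgroup of $\pi_1(C)$ acts on $L$ by scalars. This is
impossible, since $L$ is strongly irreducible of rank
$\ge 2$.

By Theorem \ref{main}, $V$ is arithmetic. Restricting it to
$\{c\}\times C$ we get (b).

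Now let $k=\bar\BF_p$ and assume (b). Then $C$ and $L$ have
models over a finite field, and after a twist the determinant
of the model of $L$ has finite order. The graphs of the powers
of the Frobenius endomorphism of $C$ give (a). Lafforgue's
construction (\cite{La}, Theorems VI.9 and VII.6) realizes $L$
in the cohomology of moduli of shtukas, which gives (c).
Finally, (c) implies (b), because the operations defining
geometric origin (\cite{BBD}, \S6.2.4) preserve finiteness of
the Galois orbit. \hfill\qedsymbol

\end{document}
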